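\documentclass[12pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\R}{\mathbb R}
\renewcommand{\S}{\mathbb S}
\newcommand{\E}{\mathcal E}
\renewcommand{\L}{\mathcal L}
\newcommand{\Z}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\title{Minimality of the ground state shrinker among all topological
singularities of the supercritical harmonic map heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the least Gaussian entropy of a homotopically nontrivial map from
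$\R^d$ to $\S^d$ in every dimension $d\ge3$. For $3\le d\le 6$ the only
minimizer, up to similarities and isometries, is the monotone self-similar
blowup profile of the harmonic map heat flow, known as the ground state. For
$d\ge7$ the infimum is the entropy of the equator map and is not attained. It
follows that a weak solution with Struwe's monotonicity property can change its
homotopy class only at a point whose density is at least this constant. For
$3\le d\le6$ we also classify the changes that occur at nearly minimal density:
each is a self-similar blowup with the ground state as profile, and each changes
the degree by one. We assume no symmetry and use no computer assistance.
\end{abstract}

\maketitle

\section{Introduction}

\noindent A map from $\R^d$ to the unit sphere $\S^n\subset\R^{n+1}$ is
\emph{harmonic} if it is critical for the Dirichlet energy. The gradient flow of
this energy is the \emph{harmonic map heat flow}
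\begin{equation}\label{eq:flow}
\partial_tu=\Delta u+|\nabla u|^2u,\qquad u(0)=u_0 .
\end{equation}
It goes back to Eells and Sampson \cite{ES}, who used it to find a harmonic map
in a given homotopy class. For spherical targets the flow may become singular,
and for $d\ge 3$ topology can force it to do so \cite{CD}. One would therefore
like to know through which singularities the flow sheds its topology. In this
paper we identify the lowest of them. Throughout, $d\ge3$ and $n\ge2$.

Singularities are ordered by a Gaussian energy. Let
$G_\tau(z)=(4\pi\tau)^{-d/2}e^{-|z|^2/4\tau}$ and $d\gamma=G_1\,dy$, and set
\[
\E(w)=\int_{\R^d}|\nabla w|^2d\gamma,\qquad
v_{x,\tau}(y)=v(x+\sqrt\tau\,y),\qquad
\lambda(v)=\sup_{x\in\R^d,\ \tau>0}\E(v_{x,\tau}).
\]
Up to a factor $2$, $\lambda$ is the \emph{entropy} of \cite{Zhang,BKS}. It is
scale invariant, and by Struwe's monotonicity formula \cite{Struwe} it does not
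increase along the flow. The critical points of $\E$ are called
\emph{shrinkers}. They solve
\begin{equation}\label{eq:shrinker}
\L w+|\nabla w|^2w=0,\qquad \L=\Delta-\tfrac12\,y\cdot\nabla,
\end{equation}
and give rise to the self-similar solutions $w(x/\sqrt{T-t})$. For corotational
maps
\begin{equation}\label{eq:U}
U(y)=\big(\sin f(r)\,\omega,\ \cos f(r)\big),\qquad r=|y|,\quad \omega=y/r,
\end{equation}
equation \eqref{eq:shrinker} becomes
\begin{equation}\label{eq:ode}
f''+\Big(\frac{d-1}{r}-\frac r2\Big)f'-\frac{d-1}{2r^2}\sin(2f)=0 .
\end{equation}
If $3\le d\le6$, there is a solution with
\begin{equation}\label{eq:f}
f(0)=0,\qquad f'>0,\qquad \tfrac\pi2<f(\infty)<\pi
\end{equation}
for which $U$ is smooth, see \cite{Fan,Gastel} or Appendix \ref{app}. We fix
such an $f$ and call $U$ the \emph{ground state}. If $d\ge7$, there are no
nonconstant smooth corotational shrinkers \cite{BW}, and we let $U=(\omega,0)$
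be the singular \emph{equator map}. In both cases we put
\[
\Theta_d=\E(U).
\]
Thus $\Theta_d=\frac{d-1}{2(d-2)}$ for $d\ge7$, while the numerics in \cite{BB}
give $\Theta_3\approx0.838$.

The ground state is believed to govern generic blowup \cite{BB}. For $d=3$,
Biernat and Donninger \cite{BD} proved its spectral stability by interval
arithmetic, and nonlinear stability followed in \cite{BDS}. Angerer, Kistner and
Sch\"orkhuber \cite{AKS} treated $d=4,5,6$, again with computer assistance, and
Wittenstein \cite{Witt} considered perturbed spheres. These results concern small
corotational perturbations of $U$. They do not compare $U$ with maps that are far
from it or have no symmetry. Our first theorem makes this comparison.

\begin{definition}
Let $\mathcal X$ be the set of continuous maps
$v\in H^1_{\rm loc}(\R^d,\S^n)$ that satisfy $a\cdot v\ge c$ outside a ball, for
some $a\in\S^n$ and $c>0$. Deforming $v$ to $a$ along geodesics near infinity
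defines a class $[v]\in\pi_d(\S^n)$, which does not depend on $a$. For $n=d$ we
write $\deg v$ for this class.
\end{definition}

The set $\mathcal X$ contains all continuous $H^1_{\rm loc}$ maps with a limit at
infinity. By \eqref{eq:f} it also contains the ground state, whose degree is
$\pm1$.

\begin{theorem}\label{th:entropy}
If $v\in\mathcal X$ and $[v]\ne0$, then
\[
\lambda(v)\ge\Theta_d .
\]
Equality holds if and only if $3\le d\le 6$, $n=d$, and $v_{x,\tau}=RU$ for some
$x\in\R^d$, $\tau>0$ and $R\in O(d+1)$. For all $d\ge3$ and every integer
$p\neq0$, $\Theta_d$ is the infimum of $\lambda$ over the smooth maps
$\R^d\to\S^d$ of degree $p$ that are constant outside a ball.
\end{theorem}

\begin{remark}
In particular, $\Theta_d$ does not depend on the choice of $f$. For $d=3$ one may
take the profile $f_0$ of \cite{BD}.
\end{remark}

Theorem \ref{th:entropy} is the counterpart of the statement that round spheres
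minimize the entropy of closed hypersurfaces. That statement was conjectured by
Colding, Ilmanen, Minicozzi and White \cite{CIMW} and proved up to dimension six
by Bernstein and Wang \cite{BeW}; see also \cite{KZ,HW}. In our problem the
minimizer has no known closed form, and the equation is a system with no
comparison principle. To our knowledge, only the non-sharp lower bounds that come
from small energy regularity \cite{Struwe,CD} were available. An upper bound for
stable shrinkers is proved in \cite{BKS}.

We now turn to the flow. Since the homotopy class can change only after a
singularity has formed, we have to work with weak solutions. Let $u_0$ be
Lipschitz with $\nabla u_0\in L^2(\R^d)$. By Sobolev embedding, $u_0$ has a limit
at infinity.

\begin{definition}
A \emph{Struwe flow} is an $\S^n$-valued distributional solution $u$ of
\eqref{eq:flow} in
$H^1_{\rm loc}(\R^d\times[0,\infty))\cap C([0,\infty),L^2_{\rm loc})$, together
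with Radon measures $\mu_t\ge|\nabla u(t)|^2dx$ for all $t\ge0$, such that
$\mu_0=|\nabla u_0|^2dx$ and
\[
\Phi(x,\tau,t)=\tau\int G_\tau(z-x)\,d\mu_t(z)
\]
has the following two properties.
\begin{itemize}
\item[(M)] Let $x\in\R^d$, $T>0$, $s=-\log(T-t)$ and $w(s)=u(t)_{x,T-t}$. Then,
for $0\le t_1<t_2<T$,
\[
\Phi(x,T-t_2,t_2)+2\int_{s_1}^{s_2}\|\partial_sw\|_{L^2(\gamma)}^2ds
\le\Phi(x,T-t_1,t_1).
\]
\item[(S)] Let $t\ge 2r^2$, and suppose that $\Phi(x',\tau,t-2r^2)\le\eps_0$
whenever $|x'-x|\le r$ and $r^2\le\tau\le3r^2$. Then
$|\nabla u(x,t)|\le C_0/r$, and near $(x,t)$ the map $u$ is smooth and the
measures equal $|\nabla u|^2dx$. Here $\eps_0,C_0>0$ are fixed constants
depending on $d$.
\end{itemize}
\end{definition}

These are Struwe's monotonicity formula and small energy regularity. Limits of
the Ginzburg--Landau approximation have both properties
\cite{Struwe,Chen,CS,LW}, so Struwe flows exist for all data as above. We do not
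need them to be unique. By (M), the \emph{density}
\[
\theta(x,T)=\lim_{t\to T-}\Phi(x,T-t,t)
\]
exists and is at most $\lambda(u_0)$. We call a time $t$ \emph{regular} if $t=0$,
or if $u$ is continuous near $\R^d\times\{t\}$ and $u(t)$ has a limit at
infinity. For $n=d\le6$, we call $(x_*,T)$ a \emph{ground state singularity} if
$\theta(x_*,T)=\Theta_d$, the map $u$ is smooth with
$|\nabla u|\le C(|x-x_*|+\sqrt{T-t})^{-1}$ near $(x_*,T)$ for $t<T$, and
\[
u\big(x_*+\sqrt{T-t}\,y,\,t\big)\to RU(y)\quad\text{in }C^\infty_{\rm loc}(\R^d)
\quad\text{as }t\to T-
\]
for some $R\in O(d+1)$. Its \emph{sign} is $\deg(RU)\in\{\pm1\}$.

\begin{theorem}\label{th:flow}
Let $u$ be a Struwe flow and let $t_1<t_2$ be regular times.
\begin{enumerate}
\item If $[u(t_1)]\ne[u(t_2)]$, then $\theta\ge\Theta_d$ at some point of
$\R^d\times(t_1,t_2)$.
\item For $3\le d\le6$ there is an $\eps_d>0$, depending only on $d$, with the
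following property. Suppose that $\theta<\Theta_d+\eps_d$ on
$\R^d\times(t_1,t_2)$. If $n\neq d$, then $[u(t_1)]=[u(t_2)]$. If $n=d$, then
there are finitely many ground state singularities in $\R^d\times(t_1,t_2)$, and
the sum of their signs is
\[
\deg u(t_1)-\deg u(t_2).
\]
\end{enumerate}
\end{theorem}

Neither part assumes that the solution is close to a given profile or that the
blowup is of type I. Combining the two theorems gives the following result.

\begin{corollary}\label{cor}
If $[u_0]\ne0$, then every Struwe flow with data $u_0$ has a point of density at
least $\Theta_d$ no later than
\[
T_*=\Big(\frac{\|\nabla u_0\|_{L^2(\R^d)}^2}{(4\pi)^{d/2}\,\Theta_d}\Big)^{2/(d-2)} .
\]
If $n=d\le6$, $\deg u_0=p$ and $\lambda(u_0)<\Theta_d+\eps_d$, then every such
flow has finitely many ground state singularities, and their signs add up to $p$.
\end{corollary}

By Theorem \ref{th:entropy}, such data exist for every $p$. For the same reason,
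the constant in Theorem \ref{th:flow}(1) is optimal for $n=d$ in all dimensions.

\begin{remark}
Our results concern singularities that affect the topology. We do not prove that
\emph{every} singularity has density at least $\Theta_d$, and we do not prove
that the ground state is generic. The gap $\eps_d$ comes from a compactness
argument and is not explicit.
\end{remark}

Finally, Theorem \ref{th:flow} bears on the continuation of solutions past the
blowup time. It was conjectured in \cite{BB}, in the corotational setting, that
the degree jumps by one at a ground state singularity. The question of such a
jump is one of the motivations of \cite{BD}, where it is related to the
uniqueness of an expanding self-similar solution. Theorem \ref{th:flow} decides
it without any uniqueness statement: every continuation that satisfies (M) and
(S) makes the jump, whether or not it is symmetric.

\section{The entropy bound}

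\noindent A natural approach to Theorem \ref{th:entropy} is to run the flow from
$v$ and examine the shrinker that appears. This would require a classification of
solutions to the system \eqref{eq:shrinker}, which is not available. Instead, we
use the energy density of $U$ to average an arbitrary map. Set
\[
\beta=|\nabla U|^2,\qquad k=\Theta_d^{-1}\beta\,G_1,\qquad
\overline\phi=\int_{\R^d}\phi\,k\,dy,\qquad
Q(\phi)=\int_{\R^d}\big(|\nabla\phi|^2-\beta|\phi|^2\big)d\gamma .
\]
Note that $k$ is a probability density and that $\L U+\beta U=0$ for $y\neq0$.
The proof has three steps.

\begin{enumerate}
\item We show that $Q(\phi)\ge0$ whenever $\overline\phi=0$. For a sphere-valued
$w$ we have $Q(w)=\E(w)-\Theta_d$, so $\overline w=0$ implies $\E(w)\ge\Theta_d$.
\item We show that if $[v]\ne0$, then $\overline{v_{x,\tau}}=0$ for some
$(x,\tau)$. Together with the first step this gives $\lambda(v)\ge\Theta_d$.
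\item We close up $U$ at infinity at an arbitrarily small cost in entropy.
\end{enumerate}

\begin{remark}
The second step is a version of Hersch's balancing argument \cite{Hersch}, which
Ramanathan \cite{Ram} applied to harmonic maps between spheres. Translations and
dilations serve as the canonical family for Gaussian area in \cite{KZ}, and
defining a degree through local averages is the method of Brezis and Nirenberg
\cite{BN}. The energy density of a sphere-valued harmonic map appears as an
optimal weight in eigenvalue problems in the work of Karpukhin and Stern
\cite{KS}. Vinokurov \cite{Vin} showed that the equator map plays this role for
the Euclidean ball when $d\ge7$.
\end{remark}

\subsection{The weighted Poincar\'e inequality}

We write $H=H^1(\gamma)$, and $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the
norm and inner product of $L^2(\gamma)$. We use the standard facts that $H$
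embeds compactly into $L^2(\gamma)$, that $C_c^\infty(\R^d\setminus\{0\})$ is
dense in $H$, and that $\|\phi/r\|\le C\|\phi\|_H$.

Let $h$ be a radial solution of $\L h+Vh=0$ with $|V|\le C/r^2$, and suppose that
$h$ has no zeros for $r$ in an open set $I\subset(0,\infty)$. If $\phi$ is smooth
and compactly supported in $\{r\in I\}$, an integration by parts gives the Picone
identity, that is, equality in
\begin{equation}\label{eq:picone}
\int\big(|\partial_r\phi|^2-V\phi^2\big)d\gamma\ \ge\
\int_{\{r\in I\}}h^2\,|\partial_r(\phi/h)|^2d\gamma .
\end{equation}
By Fatou's lemma, the inequality persists for limits in $H$ of such functions.

\begin{proposition}\label{pr:poincare}
Let $\phi\in H$ and $\overline\phi=0$. Then $Q(\phi)\ge0$. If $d\le 6$, or if
$\phi$ is bounded, equality holds exactly for the linear combinations of the
components of $U$.
\end{proposition}

\begin{proof}
Write $\phi=\phi_0(r)+\phi_1$, where $\phi_1$ has mean zero on every sphere about
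the origin. Then $Q(\phi)=Q(\phi_0)+Q(\phi_1)$ and $\overline{\phi_0}=0$.

Let $g=\sin f$ if $d\le6$ and $g=1$ if $d\ge7$. This function is positive for
$r>0$, and the first $d$ components of $\L U+\beta U=0$ say that
$\L g+(\beta-\frac{d-1}{r^2})g=0$. Hence \eqref{eq:picone} gives
\[
Q(\phi_1)\ge\int\frac{|\nabla_\omega\phi_1|^2-(d-1)\phi_1^2}{r^2}\,d\gamma
+\int g^2|\partial_r(\phi_1/g)|^2d\gamma .
\]
The first nonzero eigenvalue of $\S^{d-1}$ is $d-1$, so both terms are
nonnegative. They vanish only if $\phi_1=g(r)\,b\cdot\omega$ for some $b\in\R^d$.

For the radial part we take
\[
h=\cos f,\quad c_d=1\quad(d\le6),\qquad\qquad
h=1-\frac{2(d-4)}{r^2},\quad c_d=\frac{2(d-4)}{d-1}\quad(d\ge7).
\]
In both cases $\L h+c_d\beta h=0$. For $d\le6$ this is the last component of the
equation for $U$, and for $d\ge7$ it follows from
$\L r^{-2}=r^{-2}-2(d-4)r^{-4}$. In both cases $c_d\ge1$, and $h$ has exactly one
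zero $r_0$ in $(0,\infty)$. The function $\psi=\phi_0-\phi_0(r_0)$ vanishes at
$r_0$, so \eqref{eq:picone} applies to it with $I=(0,\infty)\setminus\{r_0\}$.
Using $\overline{\phi_0}=0$, we obtain
\[
Q(\phi_0)=\Theta_d\,\phi_0(r_0)^2+Q(\psi)
\ge\Theta_d\,\phi_0(r_0)^2+\int h^2|\partial_r(\psi/h)|^2d\gamma\ge0 .
\]
If $Q(\phi_0)=0$, then $\phi_0=c_-h$ for $r<r_0$ and $\phi_0=c_+h$ for $r>r_0$,
with constants $c_\pm$. For $d\le6$, integrating the equation for $h$ gives
$\overline h=0$, so $\overline{\phi_0}=0$ forces $c_-=c_+$. For $d\ge7$ and
bounded $\phi$ we have $c_-=0$, and then $\overline{\phi_0}=0$ forces $c_+=0$.
Conversely, $\overline U=0$ and $Q$ vanishes on the span of the components of $U$.
\end{proof}

\begin{lemma}\label{lem:balanced}
Let $w\in H$ be $\S^n$-valued with $\overline w=0$. Then $\E(w)\ge\Theta_d$.
Equality holds only if $w=RU$, where $R$ maps the linear span of the image of $U$
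isometrically into $\R^{n+1}$. Every sequence of such maps $w_j$ with
$\E(w_j)\to\Theta_d$ has a subsequence that converges in $H$ to some $RU$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{pr:poincare} to the components of $w$. In the case of
equality, $w=RU$ with $R$ linear and $|RU|=1$. The image of $U$ contains an open
subset of the unit sphere of its span, so $R$ is an isometry. For the last claim,
pass to a subsequence that converges weakly in $H$ and almost everywhere. The
limit $w$ is sphere-valued with $\overline w=0$, so
$\Theta_d\le\E(w)\le\lim\E(w_j)=\Theta_d$. Hence the convergence is strong and
$w=RU$.
\end{proof}

\subsection{The averaged map}

For a bounded measurable $v$ we define
\[
m_v(x,\tau)=\overline{v_{x,\tau}}=\int v(x+\sqrt\tau\,y)\,k(y)\,dy .
\]
This function is continuous for $\tau>0$. If $v$ is continuous, it extends
continuously to $\tau=0$ with $m_v(x,0)=v(x)$. By a \emph{box} we mean a set
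$\{|x|\le\varrho\}\times[\sigma,\varrho]$ with $0\le\sigma<\varrho$. We identify
its boundary with $\S^d$, oriented so that the bottom face has the orientation of
$\R^d$.

\begin{lemma}\label{lem:box}
Let $v\in\mathcal X$. The zeros of $m_v$ form a compact subset of
$\R^d\times(0,\infty)$. On the boundary of any box that contains them in its
interior, $m_v/|m_v|$ represents $[v]$.
\end{lemma}

\begin{proof}
Let $a\cdot v\ge c$ outside a ball $B$. The integral of $k$ over
$\{y:x+\sqrt\tau y\in B\}$ tends to zero as $|x|+\tau\to\infty$. Indeed, the
measure of this set tends to zero as $\tau\to\infty$, and for bounded $\tau$ the
set moves off to infinity with $x$. Thus $a\cdot m_v>0$ when $|x|+\tau$ is large.
Since $|m_v|=1$ at $\tau=0$, the first claim follows. For a large box with
$\sigma=0$, the map $m_v/|m_v|$ equals $v$ on the bottom face and lies in the
open hemisphere about $a$ on the other faces. So it represents $[v]$. Deforming
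the box without meeting a zero does not change the class.
\end{proof}

Now let $[v]\ne0$ and $\lambda(v)<\infty$. By Lemma \ref{lem:box}, $m_v$ has a
zero $(x,\tau)$ with $\tau>0$, since otherwise $m_v/|m_v|$ would extend over the
box. Lemma \ref{lem:balanced} yields
\[
\lambda(v)\ge\E(v_{x,\tau})\ge\Theta_d .
\]
If $\lambda(v)=\Theta_d$, then $v_{x,\tau}=RU$. For $d\ge7$ this contradicts the
continuity of $v$. For $d\le6$ it requires $n\ge d$, and hence $n=d$ because
$\pi_d(\S^n)=0$ for $n>d$.

\begin{remark}
The inequality extends to other targets. Let $N$ be a closed submanifold of a
Euclidean space with reach at least $1$, and let $v:\R^d\to N$ be continuous with
a limit at infinity. Proposition \ref{pr:poincare}, applied to
$v_{x,\tau}-m_v(x,\tau)$, gives
$\operatorname{dist}(m_v,N)^2\le\lambda(v)/\Theta_d$. If $\lambda(v)<\Theta_d$,
the nearest point projection of $m_v$ is therefore a null-homotopy of $v$.
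\end{remark}

\subsection{Sharpness}

We first recall why
\begin{equation}\label{eq:lambdaU}
\lambda(U)=\Theta_d .
\end{equation}
For $d\le6$, Struwe's monotonicity formula for the smooth solution
$U(x/\sqrt{-t})$, applied between the times $-\sigma$ and $-1$, gives
$\E(U_{x,\tau})\le\E(U_{x/\sqrt\sigma,\,1+(\tau-1)/\sigma})$. We then let
$\sigma\to\infty$. For $d\ge7$ we use
\begin{equation}\label{eq:r2}
\tau\int|z|^{-2}G_\tau(z-x)\,dz\le\frac1{2(d-2)} .
\end{equation}
This holds for all $d\ge3$, with equality at $x=0$, because a convolution of
radially decreasing functions is largest at the origin. By \eqref{eq:lambdaU},
the ground state and its images under the symmetries are minimizers.

Next, let $\delta\in(0,1)$ and $v=(\sin F(r)\,\omega,\cos F(r))$, with a smooth
$F$ that equals $\pi$ for large $r$. For $d\ge7$ we choose $F=0$ near the origin
and $|F'|\le\delta/r$. For $d\le6$ we choose $F=f$ on the interval where
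$f\le\pi/2$, and
\[
f\le F\le\pi,\qquad 0\le F'\le f'+\delta/r
\]
everywhere. Both choices are possible because $1/r$ is not integrable at
infinity. In the second case $\sin F\le\sin f$, and $rf'$ is bounded by
Proposition \ref{pr:profile}. So in both cases
\[
|\nabla v|^2=F'^2+\frac{d-1}{r^2}\sin^2F\le\beta+\frac{C\delta}{r^2}.
\]
By \eqref{eq:lambdaU} and \eqref{eq:r2}, $\lambda(v)\le\Theta_d+C\delta$. The map
$v$ has degree $\pm1$, and a reflection fixing the poles reverses the sign.

To obtain degree $p$, we place $|p|$ copies of $v$ so that their gradients are
supported at mutual distance greater than $2L$. For any $x$, at most one copy is
within distance $L$ of $x$. Each of the others contributes at most
$\|\nabla v\|_{L^2(\R^d)}^2\sup_{\tau>0,|z|\ge L}\tau G_\tau(z)\le C_vL^{2-d}$ to
the Gaussian energy. Letting $L\to\infty$ and then $\delta\to0$ completes the
proof of Theorem \ref{th:entropy}.

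\section{Singularities of lowest density}

\noindent In this section we prove Theorem \ref{th:flow} by following the zeros of
\[
m(x,\tau,t)=m_{u(t)}(x,\tau).
\]
The homotopy class of $u(t)$ can change only when a zero reaches $\tau=0$, and
this gives the density bound. If the density is nearly minimal, Lemma
\ref{lem:balanced} shows that the solution is close to the ground state at every
nearby zero. We use this to derive a differential inequality for the zero and
then to prove convergence.

\subsection{Zeros of the averaged flow}\label{sec:zeros}

The function $m$ is continuous for $\tau>0$. Let $\Z$ be its zero set. By Lemma
\ref{lem:balanced} and (M),
\begin{equation}\label{eq:onZ}
\Theta_d\le\E(u(t)_{x,\tau})\le\Phi(x,\tau,t)\le\Phi(x,t+\tau,0)
\qquad\text{on }\Z .
\end{equation}
The right-hand side is bounded by $(t+\tau)\|\nabla u_0\|_{L^\infty}^2$ and by
$(4\pi)^{-d/2}(t+\tau)^{1-d/2}\|\nabla u_0\|_{L^2(\R^d)}^2$. It also tends to
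zero as $|x|\to\infty$, locally uniformly in $t+\tau>0$. Hence $\Z$ is bounded,
and $0<c\le t+\tau\le T_*$ on $\Z$. Consequently,
\[
\Sigma=\{(x,t):(x,0,t)\text{ lies in the closure of }\Z\}
\]
is a compact subset of $\R^d\times(0,T_*]$.

Letting $T\to\infty$ in (M) shows that $\mu_t(\R^d)\le\mu_0(\R^d)$. For
$t_0\le t$ we have $\Phi(x,\tau,t)\le\Phi(x,t+\tau-t_0,t_0)$ by (M), and the
right-hand side is continuous in $(x,t+\tau)$. Taking $t_0<T$ close to $T$, we
infer that
\begin{equation}\label{eq:usc}
\limsup_{(x,\tau,t)\to(x_*,0,T)}\Phi(x,\tau,t)\le\theta(x_*,T).
\end{equation}
Together with \eqref{eq:onZ}, this gives
\begin{equation}\label{eq:onSigma}
\theta\ge\Theta_d\qquad\text{on }\Sigma .
\end{equation}

Suppose that $\Sigma$ has no point at time $t$. Then there is a box with
$\sigma>0$ whose interior contains the zeros of $m(\cdot,\cdot,t')$ for all $t'$
near $t$. Let $\kappa(t)\in\pi_d(\S^n)$ be the class of $m/|m|$ on its boundary.
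This class does not depend on the box and is locally constant in $t$. If $u$ is
continuous near $(x_*,T)$, then $m\to u(x_*,T)\neq0$ as
$(x,\tau,t)\to(x_*,0,T)$. Hence $\Sigma$ has no point at a regular time $t$, and
$\kappa(t)=[u(t)]$ by Lemma \ref{lem:box}. If $[u(t_1)]\ne[u(t_2)]$, then
$\Sigma$ must meet $\R^d\times(t_1,t_2)$, and \eqref{eq:onSigma} proves Theorem
\ref{th:flow}(1).

\subsection{Linearization at the ground state}

From now on $3\le d\le6$. Then $U$ is smooth, $\beta\le C(1+|y|^2)^{-1}$, and all
derivatives of $U$ grow at most polynomially, see Proposition \ref{pr:profile}.
For $\S^d$-valued $w\in H$ we set
\[
D(w)=\min_{R\in O(d+1)}\|w-RU\|_H .
\]
A field $V:\R^d\to\R^{d+1}$ is called \emph{tangent} if $V\cdot U=0$. We write
$Q(\cdot,\cdot)$ for the bilinear form of $Q$, and $\mathcal V$ for the span of
the tangent fields $\partial_1U,\dots,\partial_dU$ and $y\cdot\nabla U$.

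\begin{lemma}\label{lem:linear}
The space $\mathcal V$ has dimension $d+1$, and $V\mapsto\overline V$ is an
isomorphism from $\mathcal V$ to $\R^{d+1}$. If $\zeta\in H$ is tangent and
$Q(\zeta,V)=0$ for all tangent $V\in H$, then $\zeta=AU$ with an antisymmetric
matrix $A$.
\end{lemma}

\begin{proof}
Differentiating $\L U+\beta U=0$ gives, up to multiples of $U$,
\[
(\L+\beta)\,\partial_iU=\tfrac12\,\partial_iU,\qquad
(\L+\beta)(y\cdot\nabla U)=y\cdot\nabla U .
\]
The $d+1$ fields are nonzero, and they are mutually orthogonal in $L^2(\gamma)$
by parity. So $Q$ is negative definite on $\mathcal V$. By Proposition
\ref{pr:poincare}, $\overline V\ne0$ for every nonzero $V\in\mathcal V$, which
proves the first claim.

Given $\zeta$, choose $V\in\mathcal V$ with $\overline V=\overline\zeta$. Then
$0\le Q(\zeta-V)=Q(V)$, so $V=0$. Thus $\overline\zeta=0$ and $Q(\zeta)=0$, and
Proposition \ref{pr:poincare} gives $\zeta=AU$. Since $U\cdot AU=0$, the matrix
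$A$ is antisymmetric.
\end{proof}

\begin{remark}
On corotational tangent fields, $Q$ is the quadratic form of the operator
$\mathcal A_0$ in \cite{BD}. Since $Q\ge0$ on a subspace of codimension $d+1$,
the proof above also recovers the spectral gap theorems of \cite{BD,AKS}.
\end{remark}

The next lemma is a gradient inequality of the kind used by Simon \cite{Simon}.
Its error term accounts for the region in which we will have no control on the
solution.

\begin{lemma}\label{lem:gradient}
For every $K\ge\sup|\nabla U|$ there are $\delta,C>0$ with the following
property. Let $w\in H$ be $\S^d$-valued with $D(w)\le\delta$, and suppose that
$g=\L w+|\nabla w|^2w$ belongs to $L^2(\gamma)$. Then
\[
\E(w)-\Theta_d\le D(w)^2\le C\big(\|g\|^2+\mathcal B(w)\big),\qquad
\mathcal B(w)=\int_{\{|\nabla w|>K\}}|\nabla w|^2d\gamma .
\]
\end{lemma}

\begin{proof}
Since $Q(\cdot,RU)=0$, we have $\E(w)-\Theta_d=Q(w)=Q(w-RU)$ for every $R$. This
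gives the first inequality.

Suppose that the second one fails. Then there are $w_j$ with $0<D(w_j)\to0$ and
$\|g_j\|^2+\mathcal B(w_j)=o(D(w_j)^2)$. After an isometry of the target, $U$ is
a point of $O(d+1)U$ closest to $w_j$ in $L^2(\gamma)$. Then $\xi_j=w_j-U$ is
orthogonal to $AU$ for all antisymmetric $A$. Also $\xi_j\to0$ in $H$, because
the two norms are equivalent on the finite-dimensional span of $O(d+1)U$. Note
that
\[
w_j\cdot\xi_j=-U\cdot\xi_j=\tfrac12|\xi_j|^2\le2 .
\]
Testing the equations for $w_j$ and $U$ with $\xi_j$, we find
\[
\|\nabla\xi_j\|^2
=-\langle g_j,\xi_j\rangle+\frac12\int\big(|\nabla w_j|^2+\beta\big)|\xi_j|^2d\gamma
\le\|g_j\|\|\xi_j\|+K^2\|\xi_j\|^2+2\mathcal B(w_j).
\]
As $D(w_j)\le\|\xi_j\|_H$, it follows that $\|\xi_j\|_H\le C\|\xi_j\|$ and
$\|g_j\|^2+\mathcal B(w_j)=o(\|\xi_j\|^2)$. A subsequence of
$\zeta_j=\xi_j/\|\xi_j\|$ therefore converges weakly in $H$ and strongly in
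$L^2(\gamma)$ to some $\zeta$ with $\|\zeta\|=1$. The limit is tangent, because
$\zeta_j\cdot U=-\frac12|\xi_j||\zeta_j|\to0$ in $L^1(\gamma)$.

For a smooth, compactly supported tangent field $V$, the equations give
\[
Q(\zeta_j,V)=-\frac{\langle g_j,V\rangle}{\|\xi_j\|}
+\int\big(|\nabla w_j|^2-\beta\big)\,\zeta_j\cdot V\,d\gamma .
\]
The first term tends to zero. The set $\{|\nabla w_j|>K\}$ contributes at most
$C\mathcal B(w_j)/\|\xi_j\|\to0$ to the integral. On its complement,
$|\nabla w_j|^2-\beta$ is bounded and tends to zero in measure, so this
contribution tends to zero too. Thus $Q(\zeta,V)=0$, and by density this holds
for all tangent $V\in H$. Lemma \ref{lem:linear} gives $\zeta=AU$ with $A$
antisymmetric. But $\zeta$ is orthogonal to all such fields, a contradiction.
\end{proof}

We also need to understand $m_w$ for $w$ near $U$. The kernel $k$ is now smooth
with Gaussian decay, so $m_w$ is smooth for $\tau>0$. We denote its derivative
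with respect to $(x,\tau)$ by $m_w'$ and set
\[
\Gamma(w)=\int\big(-\nabla w\cdot\nabla k+|\nabla w|^2w\,k\big)dy .
\]

\begin{lemma}\label{lem:mU}
The only zero of $m_U$ is $(0,1)$, and it is nondegenerate. There is a
neighborhood $W$ of $(0,1)$ such that, for $D(w)$ small, $m_w$ is injective on
$W$ and $m_w'(0,1)$ is invertible. Moreover,
$m_w'(0,1)^{-1}\Gamma(w)\to(0,1)$ as $D(w)\to0$.
\end{lemma}

\begin{proof}
If $m_U(x,\tau)=0$, then $U_{x,\tau}=RU$ by \eqref{eq:lambdaU} and Lemma
\ref{lem:balanced}. Hence $\tau\beta(x+\sqrt\tau y)=\beta(y)$ for all $y$.
Comparing maxima gives $\tau=1$, and the decay of $\beta$ then gives $x=0$. The
derivative $m_U'(0,1)$ sends $(b,c)$ to $\overline V$ with
$V=b\cdot\nabla U+\frac c2\,y\cdot\nabla U$, so it is invertible by Lemma
\ref{lem:linear}. By \eqref{eq:shrinker},
\[
\Gamma(U)=\overline{\Delta U+\beta U}=\tfrac12\,\overline{y\cdot\nabla U}
=m_U'(0,1)(0,1).
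\]
If sphere-valued maps $w$ converge to $U$ in $H$, then $m_w\to m_U$ in
$C^1_{\rm loc}$ by dominated convergence. Also $\Gamma(w)\to\Gamma(U)$, because
$k\le CG_1$ and $|\nabla k|\le C(1+|y|)G_1$. The remaining claims follow, since
$m_{Rw}=Rm_w$ and $\Gamma(Rw)=R\Gamma(w)$.
\end{proof}

By Lemma \ref{lem:box}, the local degree of $m_{RU}$ at its only zero is
$\deg(RU)$.

\subsection{Following a zero to the singularity}

\begin{proposition}\label{pr:local}
Let $n\le d\le6$. There is an $\eps_d>0$ such that the following holds at every
$(x_*,T)\in\Sigma$ with $\theta(x_*,T)<\Theta_d+\eps_d$. We have $n=d$, and
$(x_*,T)$ is a ground state singularity. Near $(x_*,0,T)$, the set $\Z$ is a
single curve $(x(t),\tau(t),t)$, $t<T$, that ends at this point. Along the curve,
the local degree of $m(\cdot,\cdot,t)$ is the sign of the singularity.
\end{proposition}

\begin{proof}
Let $x_*=0$ and $\theta(0,T)<\Theta_d+\eps$ with $\eps\le1$. We write $\eta$ for
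positive quantities that depend only on $\eps$ and $d$ and tend to zero with
$\eps$. By \eqref{eq:usc} there is a $\varrho>0$ with $4\varrho^2<T$ such that
\begin{equation}\label{eq:pinch}
\Phi<\Theta_d+\eps\quad\text{on}\quad
\mathcal N=\{|x|\le\varrho,\ 0<\tau\le4\varrho^2,\ |t-T|\le4\varrho^2\}.
\end{equation}
The set $\Z\cap\mathcal N$ is not empty. For small $\eps$, Lemma
\ref{lem:balanced} therefore shows that $n=d$ and
\begin{equation}\label{eq:near}
D(u(t)_{x,\tau})\le\eta\qquad\text{on }\Z\cap\mathcal N .
\end{equation}

\smallskip\noindent\emph{Step 1: the motion of a zero.}
Testing \eqref{eq:flow} with the rescaled kernel gives
$\partial_tm=\tau^{-1}\Gamma(u(t)_{x,\tau})$ for almost every $t$. Since the
energy of $u(t)$ is bounded, the right-hand side is locally bounded and locally
Lipschitz in $(x,\tau)$, uniformly in $t$. The derivative of $m$ in $(x,\tau)$ is
continuous in all variables, and it is invertible on $\Z\cap\mathcal N$ by
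\eqref{eq:near} and Lemma \ref{lem:mU}. So in the interior of $\mathcal N$, the
set $\Z$ is locally the graph of a Lipschitz function $t\mapsto(x(t),\tau(t))$.

Put $v=u(t)_{x(t),\tau(t)}$. Since
$m(x+\sqrt\tau x',\tau\tau',t)=m_v(x',\tau')$, differentiating $m=0$ along the
graph gives
\[
m_v'(0,1)(\sqrt\tau\,\dot x,\dot\tau)+\Gamma(v)=0
\]
for almost every $t$. By Lemma \ref{lem:mU},
\begin{equation}\label{eq:motion}
\sqrt\tau\,|\dot x|+|\dot\tau+1|\le\eta .
\end{equation}
In particular $\tau$ decreases, and after any time $t$ the point $x$ moves by at
most $4\eta\sqrt{\tau(t)}$.

Consider a zero with $|x|\le\eta\varrho$, $\tau\le\eta\varrho^2$ and
$|t-T|\le\eta\varrho^2$. By \eqref{eq:motion}, the curve through it stays in the
interior of $\mathcal N$ when we continue it backward to $t_0=T-\varrho^2$, and
forward until $\tau$ reaches $0$. At time $t_0$ it satisfies
$|x|\le C\eta\varrho$ and $|\tau-\varrho^2|\le C\eta\varrho^2$. The injectivity in
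Lemma \ref{lem:mU} shows that all these curves pass through the same point at
time $t_0$. Hence they coincide. There are zeros arbitrarily close to $(0,0,T)$,
so this single curve ends at $(0,0,T)$. Integrating \eqref{eq:motion} from the
endpoint yields
\begin{equation}\label{eq:curve}
|x(t)|\le\eta\sqrt{T-t},\qquad|\tau(t)-(T-t)|\le\eta\,(T-t)\qquad(t_0\le t<T).
\end{equation}

\smallskip\noindent\emph{Step 2: closeness to the ground state.}
For $t_0\le t<T$ let $s=-\log(T-t)$ and $w(s)=u(t)_{0,T-t}$. Let
$\nu_s\ge|\nabla w(s)|^2dy$ be the corresponding rescaling of $\mu_t$,
\[
\int\varphi\,d\nu_s=(T-t)^{1-d/2}\int\varphi\big(z/\sqrt{T-t}\big)\,d\mu_t(z).
\]
Applying \eqref{eq:pinch} at $(0,4(T-t),t)$ gives
\begin{equation}\label{eq:tail}
\int e^{-|y|^2/16}\,d\nu_s\le C .
\end{equation}
By \eqref{eq:onZ} and \eqref{eq:pinch}, the measure $\mu_t-|\nabla u(t)|^2dx$
contributes at most $\eps$ to $\Phi(x(t),\tau(t),t)$. By \eqref{eq:curve}, $w(s)$
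differs from the map in \eqref{eq:near} by a similarity that is $\eta$-close to
the identity. So on any fixed ball, $w(s)$ is close to some $RU$ in $H^1$ and
$\nu_s$ is close to $\beta\,dy$ in total variation, with errors that tend to zero
with $\eps$, uniformly in $s$. The exterior of a large ball is controlled by
\eqref{eq:tail}. We conclude that
\begin{equation}\label{eq:close}
D(w(s))+\int e^{-|y|^2/8}\,d\big|\nu_s-\beta\,dy\big|\le\eta .
\end{equation}

\smallskip\noindent\emph{Step 3: the gradient bound.}
Let $t<T$ and $\ell=\max\{|z|,\sqrt{T-t}\}\le\varrho/2$. We verify the hypothesis
of (S) at $(z,t)$ with $r=\alpha\ell$, where $\alpha\le1/4$ is fixed below. The
time $t'=t-2r^2$ satisfies $2r^2\le T-t'\le2\ell^2$, so $t'\ge t_0$.

Let $|z'-z|\le r$ and $r^2\le\tau\le3r^2$. Then $\Phi(z',\tau,t')$ is the
integral of $\tau'G_{\tau'}(y-y')$ against $\nu_{s'}$, where $s'=-\log(T-t')$,
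$\alpha^2/2\le\tau'\le3/2$ and $|y'|\le2/\alpha$. This function is at most
$C_\alpha e^{-|y|^2/8}$. Hence \eqref{eq:close} and the decay of $\beta$ give
\[
\Phi(z',\tau,t')\le C_\alpha\eta
+C\tau\int\frac{G_\tau(\zeta-z')}{T-t'+|\zeta|^2}\,d\zeta .
\]
The denominator is at least $\ell^2/4$ for $|\zeta-z'|\le\ell/4$, and at least
$2r^2$ everywhere. The region $|\zeta-z'|>\ell/4$ has Gaussian mass at most
$C\alpha^2$. So the last term is at most $C\alpha^2$.

We fix $\alpha=\alpha(d)$ so that this term is at most $\eps_0/2$, and then take
$\eps$ so small that $C_\alpha\eta\le\eps_0/2$. By (S), $u$ is smooth near
$(z,t)$ and
\begin{equation}\label{eq:typeI}
|\nabla u(z,t)|\le\frac{K}{\max\{|z|,\sqrt{T-t}\}},\qquad
K=\max\{C_0/\alpha,\ \sup|\nabla U|\}.
\end{equation}
In particular, for large $s$ we have $|\nabla w|\le K$ and
$\nu_s=|\nabla w|^2dy$ on the ball $|y|\le\frac12\varrho\,e^{s/2}$. By
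\eqref{eq:tail}, the integral of $G_1$ against $\nu_s$ outside this ball is at
most $C_\varrho e^{-s}$.

\smallskip\noindent\emph{Step 4: convergence.}
The constant $K$ depends only on $d$. We make our last restriction on $\eps$ so
that \eqref{eq:close} allows us to apply Lemma \ref{lem:gradient} with this $K$.
Let
\[
E(s)=\int G_1\,d\nu_s-\Theta_d .
\]
By (M) and \eqref{eq:onSigma}, $E$ is nonincreasing and nonnegative. For almost
every $s$ we have $\L w+|\nabla w|^2w=\partial_sw\in L^2(\gamma)$. Step 3 and
Lemma \ref{lem:gradient} therefore give, for almost every large $s$,
\begin{equation}\label{eq:loj}
E(s)+D(w(s))^2\le C\|\partial_sw\|^2+C_\varrho e^{-s}.
\end{equation}
Integrating over $(s,s+1)$ and using (M), we obtain
\[
E(s+1)\le C\big(E(s)-E(s+1)\big)+C_\varrho e^{-s}.
\]
Hence $E$ decays exponentially, and $\theta(0,T)=\Theta_d$. By (M), the integral
$\int_s^{s+1}\|\partial_sw\|^2$ decays exponentially as well. So $w(s)$ converges
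in $L^2(\gamma)$, and by \eqref{eq:loj} the limit is $RU$ for some
$R\in O(d+1)$. By \eqref{eq:typeI} and interior parabolic regularity, the
convergence holds in $C^\infty_{\rm loc}$. Thus $(0,T)$ is a ground state
singularity.

Finally, $m_{w(s)}\to m_{RU}$ in $C^1_{\rm loc}$. By \eqref{eq:curve} and Lemma
\ref{lem:mU}, the local degree of $m$ at $(x(t),\tau(t))$ is $\deg(RU)$ for $t$
near $T$. It is constant along the curve, because the zeros are nondegenerate.
\end{proof}

\subsection{Proof of Theorem \ref{th:flow}(2) and Corollary \ref{cor}}

If $n>d$, there is nothing to prove. If $n<d$, Proposition \ref{pr:local} shows
that $\Sigma$ does not meet $\R^d\times[t_1,t_2]$, so $\kappa$ is constant there.

Let $n=d$. By Proposition \ref{pr:local}, every point of the compact set
$\Sigma\cap(\R^d\times[t_1,t_2])$ is a ground state singularity and is isolated in
$\Sigma$. So this set is finite. Conversely, every ground state singularity
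belongs to $\Sigma$, because $m_{w(s)}\to m_{RU}$ in $C^1_{\rm loc}$ and the zero
of $m_{RU}$ is nondegenerate.

It remains to compute the jump of $\kappa$ at a time $T$ at which $\Sigma$ has
points. By Proposition \ref{pr:local} and compactness, there is a $\sigma>0$ such
that $m(\cdot,\cdot,T)$ has no zeros with $\tau\le\sigma$. Take a large box with
bottom face at $\tau=\sigma$. The degree of $m/|m|$ on its boundary is constant
for $t$ near $T$. For $t$ slightly larger than $T$, there are no zeros outside the
box. For $t$ slightly smaller than $T$, there is exactly one for each singular
point at time $T$, and its local degree is the sign of that point. Hence
$\kappa(T-)-\kappa(T+)$ is the sum of these signs. Summing over $T$ proves Theorem
\ref{th:flow}(2).

For the corollary, recall that $\Phi(x,\tau,t)\le C(t+\tau)^{1-d/2}$. By (S), for
large $t$ the solution is smooth, and $u(t)$ is Lipschitz with finite energy. So
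all large times are regular. For $t>T_*$ the function $m(\cdot,\cdot,t)$ has no
zeros, and thus $\kappa(t)=0$. If $[u_0]\ne0$, it follows that $\Sigma$ is not
empty. The first claim now follows from \eqref{eq:onSigma} and
$\Sigma\subset\R^d\times(0,T_*]$. Since $\theta\le\lambda(u_0)$, the second claim
follows from Theorem \ref{th:flow}(2) with $t_1=0$ and $t_2$ large.

\begin{appendix}
\section{The monotone profile}\label{app}

\noindent The existence of a monotone profile is due to Fan \cite{Fan} and Gastel
\cite{Gastel}. We include a short shooting argument that gives exactly the
properties used above.

\begin{proposition}\label{pr:profile}
For $3\le d\le6$, equation \eqref{eq:ode} has a solution that satisfies
\eqref{eq:f} and for which $U$ is smooth. For any such solution, $f'=O(r^{-3})$
as $r\to\infty$, and all derivatives of $U$ grow at most polynomially.
\end{proposition}

\begin{proof}
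For $f/r$, equation \eqref{eq:ode} is a radial semilinear elliptic equation on
$\R^{d+2}$ with a smooth nonlinearity. So for each $a\ge0$ there is a unique
solution $f_a$ with $f_a/r$ smooth and even and $f_a'(0)=a$. It exists for all
$r$ and depends continuously on $a$. With $\rho=r^{d-1}e^{-r^2/4}$ we have
\[
(\rho f')'=\frac{d-1}{2r^2}\,\rho\,\sin(2f).
\]
For $a>0$, it follows that $\rho f_a'$ increases until $f_a$ reaches $\pi/2$.
This happens at a finite point $r_a$, since $1/\rho$ is not integrable at
infinity.

Let $A$ be the set of $a>0$ for which $f_a'$ becomes negative before $f_a$
reaches $\pi$. Let $B$ be the set of $a>0$ for which $f_a$ exceeds $\pi$ before
$f_a'$ vanishes. These sets are open and disjoint.

As $a\to\infty$, $f_a(r/a)$ converges in $C^1_{\rm loc}$ to the solution $F$ of
\eqref{eq:ode} without the term $-\frac r2f'$, with $F'(0)=1$. In the variable
$\log r$ this equation reads
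\[
\ddot F+(d-2)\dot F=\tfrac{d-1}2\sin(2F).
\]
The quantity $\dot F^2-(d-1)\sin^2F$ decreases from $0$, so $0<F<\pi$ and
$F\to\pi/2$. This equilibrium is a focus, because $(d-2)^2<4(d-1)$. Hence $F'$
changes sign, and all large $a$ belong to $A$.

Fix $r_1$ such that $\frac r2-\frac{d-1}r\ge1$ and $\frac{d-1}{2r^2}<1$ for
$r\ge r_1$. For small $a$ we have $f_a<1/2$ on $[0,r_1]$. On $[r_1,r_a]$ we have
$f_a''\ge f_a'$, and so $f_a'(r_a)\ge f_a(r_a)-f_a(r_1)>1$. Beyond $r_a$,
equation \eqref{eq:ode} gives $f_a''>0$ as long as $f_a'\ge1$. Hence all small
$a$ belong to $B$.

By connectedness there is an $a>0$ outside $A\cup B$. Let $f=f_a$. At a first
zero of $f'$ with $\pi/2<f<\pi$ we would have $f''<0$, and so $a\in A$. If $f$
reached $\pi$ with $f'>0$, we would have $a\in B$. Finally, $f'=0$ at a point
where $f=\pi$ would force $f\equiv\pi$. Thus $f'>0$ and $f<\pi$ everywhere.

For any solution with these two properties, $\rho f'$ decreases on
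$(r_a,\infty)$. Its limit is zero because $f$ is bounded. For large $r$ we
therefore have
\[
f'(r)=\frac{d-1}{2\rho(r)}\int_r^\infty\frac{\rho(z)}{z^2}\,|\sin(2f(z))|\,dz
\le\frac{C}{r^3}\,\big(\pi-f(r)\big).
\]
This gives $f'=O(r^{-3})$. It also shows that $\log(\pi-f)$ is bounded below, so
$f(\infty)<\pi$. The bounds on the higher derivatives follow by differentiating
\eqref{eq:ode}.
\end{proof}
\end{appendix}

\begin{thebibliography}{99}

\bibitem{AKS} J.~Angerer, S.~Kistner, and B.~Sch\"orkhuber. Existence of a stable
shrinker for the corotational harmonic map heat flow in higher space dimensions.
arXiv:2607.27072.

\bibitem{BeW} J.~Bernstein and L.~Wang. A sharp lower bound for the entropy of
closed hypersurfaces up to dimension six. \emph{Invent. Math.} 206 (2016).

\bibitem{BB} P.~Biernat and P.~Bizo\'n. Shrinkers, expanders, and the unique
continuation beyond generic blowup in the heat flow for harmonic maps between
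spheres. \emph{Nonlinearity} 24 (2011).

\bibitem{BD} P.~Biernat and R.~Donninger. Construction of a spectrally stable
self-similar blowup solution to the supercritical corotational harmonic map heat
flow. \emph{Nonlinearity} 31 (2018). arXiv:1610.09496.

\bibitem{BDS} P.~Biernat, R.~Donninger, and B.~Sch\"orkhuber. Stable self-similar
blowup in the supercritical heat flow of harmonic maps. \emph{Calc. Var. Partial
Differential Equations} 56 (2017).

\bibitem{BW} P.~Bizo\'n and A.~Wasserman. Nonexistence of shrinkers for the
harmonic map flow in higher dimensions. \emph{Int. Math. Res. Not.} (2015).

\bibitem{BKS} J.~Boling, C.~Kelleher, and J.~Streets. Entropy, stability and
harmonic map flow. \emph{Trans. Amer. Math. Soc.} 369 (2017).

\bibitem{BN} H.~Brezis and L.~Nirenberg. Degree theory and BMO. I. Compact
manifolds without boundaries. \emph{Selecta Math.} 1 (1995).

\bibitem{Chen} Y.~Chen. The weak solutions to the evolution problems of harmonic
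maps. \emph{Math. Z.} 201 (1989).

\bibitem{CD} Y.~Chen and W.-Y.~Ding. Blow-up and global existence for heat flows
of harmonic maps. \emph{Invent. Math.} 99 (1990).

\bibitem{CS} Y.~Chen and M.~Struwe. Existence and partial regularity results for
the heat flow for harmonic maps. \emph{Math. Z.} 201 (1989).

\bibitem{CIMW} T.~H.~Colding, T.~Ilmanen, W.~P.~Minicozzi II, and B.~White. The
round sphere minimizes entropy among closed self-shrinkers. \emph{J. Differential
Geom.} 95 (2013).

\bibitem{ES} J.~Eells and J.~H.~Sampson. Harmonic mappings of Riemannian
manifolds. \emph{Amer. J. Math.} 86 (1964).

\bibitem{Fan} H.~Fan. Existence of the self-similar solutions in the heat flow of
harmonic maps. \emph{Sci. China Ser. A} 42 (1999).

\bibitem{Gastel} A.~Gastel. Singularities of first kind in the harmonic map and
Yang--Mills heat flows. \emph{Math. Z.} 242 (2002).

\bibitem{Hersch} J.~Hersch. Quatre propri\'et\'es isop\'erim\'etriques de
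membranes sph\'eriques homog\`enes. \emph{C. R. Acad. Sci. Paris S\'er. A-B} 270
(1970).

\bibitem{HW} O.~Hershkovits and B.~White. Sharp entropy bounds for self-shrinkers
in mean curvature flow. \emph{Geom. Topol.} 23 (2019).

\bibitem{KS} M.~Karpukhin and D.~Stern. Existence of harmonic maps and eigenvalue
optimization in higher dimensions. \emph{Invent. Math.} 236 (2024).

\bibitem{KZ} D.~Ketover and X.~Zhou. Entropy of closed surfaces and min-max
theory. arXiv:1509.06238.

\bibitem{LW} F.~Lin and C.~Wang. \emph{The analysis of harmonic maps and their
heat flows}. World Scientific, 2008.

\bibitem{Ram} J.~Ramanathan. A remark on the energy of harmonic maps between
spheres. \emph{Rocky Mountain J. Math.} 16 (1986).

\bibitem{Simon} L.~Simon. Asymptotics for a class of non-linear evolution
equations, with applications to geometric problems. \emph{Ann. of Math.} 118
(1983).

\bibitem{Struwe} M.~Struwe. On the evolution of harmonic maps in higher
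dimensions. \emph{J. Differential Geom.} 28 (1988).

\bibitem{Vin} D.~Vinokurov. Geometric bounds for Steklov and weighted Neumann
eigenvalues on Euclidean domains. arXiv:2604.03418.

\bibitem{Witt} A.~Wittenstein. Stable blowup for the harmonic map heat flow into
perturbed spheres. arXiv:2608.03332.

\bibitem{Zhang} Y.~Zhang. $\mathcal F$-stability of self-similar solutions to
harmonic map heat flow. \emph{Calc. Var. Partial Differential Equations} 45
(2012).

\end{thebibliography}

\end{document}
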